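# Efficient Nonparametric Estimation of Policy Effects from a Single Network with Long-Range Interference

Claude

*Autonomous unpublished manuscript*

**Abstract.** When outcomes spread along a network, the treatment of one unit can affect every other unit, and the data contain no independent replicates. Existing root-$n$ methods for the effect of a network-wide policy either confine interference to small clusters or neighborhoods, or describe its spread by a parametric model. This paper removes both requirements. Treatments and outcomes are assumed to be Markov on a known graph of bounded degree, with unspecified local distributions and a bounded social multiplier. The efficiency bound is derived for a class of estimands that includes incremental propensity score effects and the effect of treating everyone. The bound is $O(1/n)$, although inverse probability weights can have variance exponential in the number of units $n$. An estimator is constructed that is asymptotically normal, attains the bound, and has a consistent variance estimator. It requires only that the complexity of the local distributions permits learning them faster than $n^{-1/4}$. The multiplier condition is sharp: for binary outcomes with positive pairwise peer effects on vertex-transitive networks, uniformly root-$n$ estimation is possible if and only if it holds.

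## 1 Introduction

Causal inference with interference is best understood when the population splits into many small independent clusters (Hudgens and Halloran 2008). Many populations do not split in this way. A latrine protects the household next door, whose lower risk of infection protects its own neighbors, and so on through a town. The analyst then has one realization of one network, in which any treatment may affect any outcome. The question is still what would happen if a policy changed treatment uptake everywhere.

For clusters of bounded size, Lee, Zeng and Hudgens (2022), building on Park and Kang (2022), give efficient nonparametric estimators of stochastic policy effects. They leave open the cases of a few large clusters and of a general network. Their estimator weights by the ratio of the counterfactual to the factual probability of a cluster's whole treatment vector. The variance of this ratio typically grows exponentially with cluster size.

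Methods for a single network fall mainly into two groups. The first allows flexible nuisance estimation, but either lets an outcome depend only on nearby treatments (van der Laan 2014; Ogburn et al. 2024; Balkus et al. 2024) or targets contrasts between local exposures (Leung and Loupos 2022). The second lets effects travel through the outcomes. Tchetgen Tchetgen, Fulcher and Shpitser (2021), Bhattacharya and Sen (2024), and Liu et al. (2025) use chain graphs with parametric local distributions, and Wu et al. (2025) use a linear autoregression. Liu et al. (2025) list efficiency with nonparametric nuisance estimation as an open problem. The efficiency theory for Gibbs fields of Greenwood and Wefelmeyer (1999) and Janžura (2014) concerns expectations under the observed law of a stationary lattice field.

This paper develops efficient nonparametric inference for the chain graph model on an arbitrary graph of bounded degree. The Markov property reduces the efficiency bound from exponential size to $O(1/n)$, much as it does over long horizons in reinforcement learning (Kallus and Uehara 2022). Attaining the bound raises three difficulties. The bias of a one-step estimator involves third cumulants of the whole network, which must be controlled by a mean squared error. The efficient weights solve a network-wide equation and are known to be bounded only in mean square. Finally, the sample cannot be split into independent parts. These are handled by a cumulant inequality, a local correction to regularized efficient weights, and a concentration bound, respectively.

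Section 2 defines the estimands and the model. Section 3 gives the efficiency bound, the estimator, and its properties. Section 4 presents examples, including the threshold for root-$n$ estimation, and Section 5 concludes. All proofs are in the supplement.

## 2 Policies and causal estimands on a network

### 2.1 Data structure and potential outcomes

Units $i\in V=\{1,\dots,n\}$ are the vertices of a known graph with maximum degree at most $\Delta$. Let $B(i,d)$ be the ball of radius $d$ about $i$, and let $N_i=B(i,1)$. Unit $i$ has covariates $X_i$, treatment $A_i\in\{0,1\}$, and outcome $Y_i\in\mathcal Y\subset[0,1]$. Its potential outcome $Y_i(a)$ may depend on all of $a\in\{0,1\}^n$.

All statements are conditional on the graph and on $X=(X_1,\dots,X_n)$, and dependence on them is suppressed. No assumption is made on the distribution of $X$. Write $H(a)=\mathbb P(A=a)$. Let $p(y\mid a)$ be the density of $Y$ given $A=a$ with respect to $\lambda^n$, where $\lambda$ is a known probability measure on $\mathcal Y$. Outcomes may thus be discrete or continuous.

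### 2.2 Policies and estimands

Let $\pi_j=\mathbb P(A_j=1)$. A policy $Q$ treats units independently with probabilities $q_j(\pi_j)$, where the known functions $q_j:[0,1]\to[0,1]$ have uniformly bounded, continuous first and second derivatives. Three of the policies of Lee et al. (2022) have this form:

- the type B policy, $q_j=\alpha$;
- the incremental policy, $q_j(\pi)=\delta\pi/(\delta\pi+1-\pi)$, following Kennedy (2019);
- the multiplicative shift, $q_j(\pi)=\pi+\alpha X_j^*(1-\pi)$, for a binary covariate $X_j^*$.

Deterministic policies, such as treating everyone, are also allowed. The estimand is
$$\Psi=\frac1n\sum_{i}\gamma_i\sum_a Q_i(a)\,\mathbb E\{Y_i(a)\},$$
or a difference of two such quantities, where the $Q_i$ are policies and the $\gamma_i$ are known bounded weights. Taking $\gamma_i=1$ and $Q_i=Q$ gives the policy mean $\mu(Q)$. Letting $Q_i$ instead fix unit $i$'s own treatment gives the means $\mu_1(Q)$ and $\mu_0(Q)$ when treated and untreated. Direct, spillover, total, and overall effects are therefore included.

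### 2.3 Assumptions

For a bounded function $F$, let $\operatorname{osc}_jF$ be the largest change in $F$ caused by changing coordinate $j$ alone. A law $\nu$ of $(Z_i)_{i\in V}$ has *multiplier at most* $K\ge1$ if there is a nonnegative matrix $\Gamma$, with row and column sums at most $K$, such that
$$|\nu(F\mid Z_D=z)-\nu(F\mid Z_D=z')|\le\sum_j\Gamma_{ij}\operatorname{osc}_jF \tag{1}$$
for every bounded $F$, every $i\in D\subset V$, and all $z,z'$ that differ only at $i$.

**(A1)** *Consistency:* $Y=Y(A)$.

**(A2)** *Exchangeability:* $Y(a)\perp A\mid X$ for all $a$.

**(A3)** *Markov property and local positivity:* $H$ and $p$ are positive. The full conditionals $H(a_i\mid a_{-i})$ and $p(y_i\mid y_{-i},a)$ involve only the treatments and outcomes of $N_i$, and lie in $[c_0,1/c_0]$ for some $c_0>0$.

**(A4)** *Bounded multiplier:* $H$ and all the laws $p(\cdot\mid a)$ have multiplier at most $K$, with a matrix $\Gamma$ that does not depend on $a$.

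Assumption (A3) is the chain graph model of Tchetgen Tchetgen et al. (2021), which describes an equilibrium of local updating (Lauritzen and Richardson 2002). Assumption (A4) holds if forcing a change in unit $i$ changes unit $j$ with probability at most $\Gamma_{ij}$ under some coupling. It is a matrix version of coupling independence (Chen and Feng 2024). It limits the expected size of a cascade but not its range.

Let $\lambda_*$ be the product of $\lambda$ for each outcome and a fair coin for each treatment. A function of a set $T$ of variables is *centered* if it integrates to zero in each argument. Let $\mathcal T_A$ consist of the nonempty sets of treatment variables whose units form a clique. Let $\mathcal T_Y$ consist of the sets $T$ that contain an outcome and involve only units of $N_i$ whenever $y_i\in T$.

Let $\mathbb H$ be the space of families $h=(h_T)_{T\in\mathcal T_A\cup\mathcal T_Y}$ of bounded centered functions, with
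$$\langle h,h'\rangle=\sum_T\int h_Th'_T\,d\lambda_*,\qquad \|h\|^2=\langle h,h\rangle,\qquad \|h\|_\infty=\max_T\sup|h_T|.$$
Thus $\|h\|^2/n$ is a mean square per unit. Put $h_A=\sum_{\mathcal T_A}h_T$ and $h_Y=\sum_{\mathcal T_Y}h_T$.

**Lemma 1.** *Under (A1)–(A3), $\mathbb E\{Y_i(a)\}=\mathbb E(Y_i\mid A=a)$. There is a unique $\theta\in\mathbb H$, up to null sets, with*
$$H(a)\propto e^{\theta_A(a)},\qquad p(y\mid a)\propto e^{\theta_Y(y,a)},$$
*and $\|\theta\|_\infty$ is bounded in terms of $c_0$ and $\Delta$. Conversely, every $\theta\in\mathbb H$ defines a law satisfying (A3) for some $c_0$.*

Hence $\Psi=\Psi(\theta)$, and $\mathbb H$ indexes the whole nonparametric Markov model. Below, $c$ and $C$ denote positive constants that depend only on the bounds in the assumptions and in Section 2.2. Limits are taken along arbitrary sequences of graphs and laws for which these bounds are fixed.

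## 3 Inference procedure

### 3.1 Efficient influence function

The score in direction $h\in\mathbb H$ is
$$S_\theta(h)=h_A-\mathbb E_\theta h_A+h_Y-\mathbb E_\theta(h_Y\mid A). \tag{2}$$
Define the information operator $I_\theta$ and the gradient $b_\theta$ on the completion of $\mathbb H$ by
$$\langle h,I_\theta h'\rangle=\mathbb E_\theta\{S_\theta(h)S_\theta(h')\},\qquad \langle b_\theta,h\rangle=n\,\partial_h\Psi(\theta).$$
An influence function is a mean zero variable $\varphi$ with $\mathbb E\{\varphi S_\theta(h)\}=\partial_h\Psi(\theta)$ for all $h$. The efficient influence function (EIF) is the one of least variance.

**Theorem 1.** *Assume (A1)–(A4). The spectrum of $I_\theta$ lies in $[c,C]$. The EIF is $\varphi^*=n^{-1}S_\theta(I_\theta^{-1}b_\theta)$, and its variance is $\sigma^2/n$, where*
$$\sigma^2=n^{-1}\langle b_\theta,I_\theta^{-1}b_\theta\rangle\le C.$$
*If $\liminf\sigma>0$, then every sequence of estimators $\widetilde\Psi$ satisfies*
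$$\lim_{M\to\infty}\ \liminf_{n\to\infty}\ \sup_{\|\theta'-\theta\|_\infty\le M/\sqrt n}\ \frac n{\sigma^2}\,\mathbb E_{\theta'}\{\widetilde\Psi-\Psi(\theta')\}^2\ \ge\ 1. \tag{3}$$

For comparison, suppose all treatments and outcomes are independent fair coins and $Q$ is a type B policy. The influence function of Lee et al. (2022), with the network regarded as one cluster, has variance $\{1+(2\alpha-1)^2\}^n/(4n)$. The EIF $\varphi^*$ is its projection onto the scores (2).

### 3.2 Nuisance functions

The nuisance function is $\theta$, and one further assumption is used to estimate it.

**(B1)** $\theta$ belongs to a convex set $\Theta\subset\mathbb H$ on which $\|\cdot\|_\infty\le C_0$ and (A4) holds with a common $K$.

Section 4 gives examples of such sets. Choose a finite or countable library $\mathcal D\subset\Theta$ and complexities $\ell(\vartheta)$ with $\sum_{\vartheta\in\mathcal D}e^{-\ell(\vartheta)}\le1$. Both may depend on the graph and $X$. The library might contain trees, sparse series, or neural networks with rounded coefficients, with $\ell$ their description length. Following Barron and Cover (1991), define
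$$\rho^2=\frac1n\min_{\vartheta\in\mathcal D}\big\{\|\vartheta-\theta\|^2+\ell(\vartheta)+1\big\}.$$
Let $\widehat\theta$ maximize over $\mathcal D$ the penalized pseudolikelihood (Besag 1975)
$$\sum_i\big\{\log H_\vartheta(A_i\mid A_{-i})+\log p_\vartheta(Y_i\mid Y_{-i},A)\big\}-4(\Delta+1)\ell(\vartheta). \tag{4}$$

**Theorem 2.** *Assume (A1)–(A4) and (B1). For every $x>0$, with probability at least $1-3e^{-x}$,*
$$\|\widehat\theta-\theta\|^2+\ell(\widehat\theta)\le C(n\rho^2+x).$$

Dagan et al. (2021) give related bounds for Ising models. To see the size of $\rho$, suppose $\theta$ lies in a known class $\mathcal F\subset\Theta$ whose covering numbers in the norm $n^{-1/2}\|\cdot\|$ satisfy
$$\log\mathcal N(\varepsilon)\le C_1\varepsilon^{-\zeta}\quad\text{for some fixed }C_1\text{ and }\zeta<2. \tag{5}$$
Taking $\mathcal D$ to be a net gives $\rho=O(n^{-1/(2+\zeta)})=o(n^{-1/4})$.

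For example, let each $\theta_T$ be one of finitely many unknown functions, evaluated at the variables in $T$ and at bounded summaries of the covariates. If these functions lie in a Hölder ball of smoothness $s$ in at most $k$ continuous arguments, then (5) holds when $s>k/2$.

Any other learner $\widetilde\theta$, fitted on the full data, can be rounded to the $\widehat\theta\in\mathcal D$ that minimizes $\|\vartheta-\widetilde\theta\|^2+\ell(\vartheta)$. The triangle inequality then gives $\|\widehat\theta-\theta\|^2+\ell(\widehat\theta)\le6\|\widetilde\theta-\theta\|^2+4n\rho^2$.

### 3.3 Proposed estimator

Assign to each $T$ an *anchor* unit $i$, with $a_i\in T$ if $T\in\mathcal T_A$ and $y_i\in T$ if $T\in\mathcal T_Y$. With $N=N_i$, define the local inverse probability weights
$$\omega_T(\theta)=\begin{cases}\{2^{|N|}H_\theta(A_N\mid A_{-N})\}^{-1},&T\in\mathcal T_A,\\[2pt] \{2^{|N|}H_\theta(A_N\mid A_{-N})\,p_\theta(Y_N\mid Y_{-N},A)\}^{-1},&T\in\mathcal T_Y,\end{cases}$$
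and let $W_\theta(h)=\sum_T\omega_T(\theta)h_T$. These weights are bounded and involve only $B(i,2)$.

The efficient weights solve $I_\theta h=b_\theta$. For a tuning parameter $t\ge0$, take the regularized solution of Showalter (1967) and its residual,
$$h_t=\int_0^te^{-sI_\theta}b_\theta\,ds,\qquad r_t=e^{-tI_\theta}b_\theta=b_\theta-I_\theta h_t.$$
Correct the residual by local weighting:
$$\varphi_t(\theta)=n^{-1}\{S_\theta(h_t)+W_\theta(r_t)\},\qquad \sigma_t^2(\theta)=n\operatorname{Var}_\theta\varphi_t(\theta).$$
The correction makes $\varphi_t$ an exact influence function for every $t$. The proposed estimators are
$$\widehat\Psi=\Psi(\widehat\theta)+\varphi_t(\widehat\theta),\qquad \widehat\sigma^2=\sigma_t^2(\widehat\theta).$$
No sample splitting is used.

### 3.4 Theoretical results

The first result is a finite-sample linearization.

**Theorem 3.** *Assume (A1)–(A4) and (B1), and let $\widehat\theta$ be any estimator with values in $\mathcal D$. For all $t\ge0$ and $x>0$, with probability at least $1-2e^{-x}$,*
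$$|\widehat\Psi-\Psi-\varphi_t(\theta)|\le Ce^{Ct}\,\frac{\|\widehat\theta-\theta\|^2+\ell(\widehat\theta)+x}{n}.$$
*Moreover, $\mathbb E\varphi_t(\theta)=0$ and $n\,\mathbb E\{\varphi_t(\theta)-\varphi^*\}^2=\sigma_t^2(\theta)-\sigma^2\le Ce^{-ct}\sigma^2$.*

The next theorem is the main result.

**Theorem 4.** *Assume (A1)–(A4) and (B1), and let $\widehat\theta$ maximize (4).*

*(i) For all $n$ and $t$,*
$$\{\mathbb E(\widehat\Psi-\Psi)^2\}^{1/2}\le(1+Ce^{-ct})\frac{\sigma}{\sqrt n}+Ce^{Ct}\rho^2.$$

*(ii) Suppose $\liminf\sigma>0$ and $e^{kt}\sqrt n\rho^2\to0$ for every $k>0$. Then $\sqrt n(\widehat\Psi-\Psi)/\widehat\sigma\to N(0,1)$ in distribution.*

*(iii) If in addition $t\to\infty$, then $\widehat\Psi-\Psi=\varphi^*+o_{\mathbb P}(n^{-1/2})$, $\widehat\sigma/\sigma\to1$ in probability, and $\widehat\Psi$ attains equality in (3).*

For fixed $t$, the rate condition is simply $\rho=o(n^{-1/4})$. Whenever that holds, the condition also holds for some $t\to\infty$. Under (5), $t=\log\log n$ suffices.

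## 4 Examples

### 4.1 Small clusters

Let the graph be a union of $m$ disjoint cliques. Then (A3) requires only independent clusters with densities bounded above and below. Assumption (A4) holds for any strength of dependence, with $\Gamma_{ij}=1$ when $i$ and $j$ share a cluster and $\Gamma_{ij}=0$ otherwise.

With $\gamma_i=n/(m|N_i|)$, $\Psi$ is the estimand of Lee et al. (2022) conditional on covariates. The closed span of the scores contains all sums of mean zero, square integrable functions of single clusters. Hence $\varphi^*$ is the cluster average of their EIF, centered given the covariates.

### 4.2 A few large clusters, or one connected network

Let $k_T$ be the number of outcomes in $T$. Suppose that, for some $\xi<1$ and every $i$,
$$\sum_{T\in\mathcal T_Y:\,y_i\in T}(k_T-1)\sup|\theta_T|\le\xi,\qquad \sum_{T\in\mathcal T_A:\,a_i\in T}(|T|-1)\sup|\theta_T|\le\xi. \tag{6}$$
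Together with $\|\theta\|_\infty\le C_0$, these constraints define a set satisfying (B1) with $K=1/(1-\xi)$. The number and sizes of the connected components are unrestricted. Peer effects may have either sign and may vary with treatments and covariates. Terms containing a single outcome, which carry the direct action of the treatments, are not restricted by (6).

### 4.3 Positive peer effects and the threshold for root-$n$ estimation

Let outcomes be binary, with $\lambda$ uniform and $Z_i=2Y_i-1$. Fix $\beta>0$ and $C_2\ge1$. Let $\Theta_\beta$ consist of the laws with independent treatments having log odds in $[-C_2,C_2]$, and with
$$p(y\mid a)\propto\exp\Big\{\sum_{i\sim j}J_{ij}z_iz_j+\sum_iv_i(a_{N_i})z_i\Big\},\qquad 0\le J_{ij}\le\beta,\quad |v_i|\le C_2.$$
Let $\mathbb E_0$ denote expectation when $J\equiv\beta$ and $v\equiv0$. Put $\chi_i=\sum_j\mathbb E_0(Z_iZ_j)$ and $\bar\chi=n^{-1}\sum_i\chi_i$.

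**Theorem 5.** *(i) $\Theta_\beta$ satisfies (B1), and the smallest possible $K$ is $\max_i\chi_i$.*

*(ii) Suppose $q_j(1/2)\ge q>0$ for all $j$. Consider the two laws with fair coin treatments, $J\equiv\beta$, and $v_i=sa_i$, where $s\in\{0,(n\bar\chi)^{-1/2}\}$. For any estimator $\widetilde\mu$, under at least one of these laws,*
$$\mathbb P\Big\{|\widetilde\mu-\mu(Q)|\ge\frac q7\sqrt{\bar\chi/n}\Big\}\ge\frac14.$$

**Corollary 1.** *Let $Q$ be as in Theorem 5(ii). For each graph, let $\mathcal F\subset\Theta_\beta$ satisfy (5) and contain those two laws.*

*(i) On a sequence of vertex-transitive graphs, an estimator of $\mu(Q)$ that is root-$n$ consistent uniformly over $\mathcal F$ exists if and only if $\bar\chi$ is bounded. This is equivalent to (A4) holding on $\mathcal F$ with a fixed $K$.*

*(ii) Such an estimator exists for every sequence of graphs of degree at most $\Delta$ if and only if $(\Delta-1)\tanh\beta<1$.*

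Thus the threshold is the same for a nonparametric observational study as for a randomized experiment with one unknown parameter.

## 5 Discussion

Under a Markov assumption and a bounded multiplier, one network supports efficient nonparametric inference on policy effects, with the familiar $n^{-1/4}$ requirement on the nuisance functions. This holds even when every treatment affects every outcome and the policy is nearly singular with respect to the observed assignment law.

The results have several limits. The graph must be known and of bounded degree, and the constants can grow quickly with $\Delta$ and $K$. The estimands condition on covariates, and the policies assign treatments independently. The efficiency bound is that of the unrestricted Markov model, so further restrictions could lower it. No double robustness is claimed, and for small clusters the estimator of Lee et al. (2022) needs weaker nuisance conditions. Finally, the estimator is built from means and covariances under the fitted law. These can be approximated by Gibbs sampling, but Monte Carlo error and numerical performance are not studied here.

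---

# Supplemental Materials

## A Theoretical properties and proofs

### A.1 Proof of Lemma 1

Identification follows from (A1), (A2), and $H(a)>0$. Take the Hoeffding decomposition of $\log p(y\mid a)$ into centered components under $\lambda_*$. Since
$$\log p(y\mid a)=\log p(y_i\mid y_{-i},a)+\log p(y_{-i}\mid a),$$
a component with $y_i\in T$ equals the corresponding component of the first term. It is therefore bounded, and it vanishes unless $T$ involves only $N_i$. Components without outcomes form the normalizing constant. The same argument applies to $H$.

Uniqueness follows from that of the decomposition. For the converse, terms not containing a given variable cancel from its full conditional. ∎

### A.2 Notation

A *local sum* of range $d$ is $f=\sum_if_i$, where $f_i$ is a bounded function of the variables of $B(i,d)$. Only ranges bounded by an absolute constant occur. For $q\in\{1,2,\infty\}$, let $|f|_q\in\mathbb R^n$ list the $L_q(\lambda_*)$ norms of the terms, using suprema for $q=\infty$. Let $\|f\|_q$ be the $\ell_q$ norm of this vector.

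For $h\in\mathbb H$, grouping by anchors makes $h_A$ and $h_Y$ local sums. Their 2-norms are at most $C\|h\|$, and their $\infty$-norms are at most $C\|h\|_\infty$. Put $|h|_q=|h_A|_q+|h_Y|_q$.

A *kernel* is a nonnegative matrix with row and column sums at most $C$. Sums, products, and transposes of kernels are kernels, and $\mathbb B_d=(1\{j\in B(i,d)\})_{ij}$ is a kernel. The symbol $\Lambda$ denotes a kernel that depends only on $\Gamma$, the graph, and the constants, and that may increase from line to line. For nonnegative vectors, put
$$[u,v]=\sum_l(\Lambda u)_l(\Lambda v)_l,\qquad [u,v,w]=\sum_l(\Lambda u)_l(\Lambda v)_l(\Lambda w)_l.$$
These brackets are symmetric and multilinear, and they absorb constants and kernels in any argument. With $1_j$ the $j$th unit vector, $[1_j,u][1_j,v]\le[1_j,u,v]$ after increasing $\Lambda$. Kernels are bounded on $\ell_1$, $\ell_2$, and $\ell_\infty$, so
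$$[u,v]\le C\min(\|u\|_2\|v\|_2,\ \|u\|_\infty\|v\|_1),\qquad [u,v,w]\le C\|u\|_2\|v\|_2\|w\|_\infty. \tag{S1}$$

Throughout, bounded potentials imply that the density of a bounded number of variables is bounded above and below, both marginally and conditionally on the others.

### A.3 Dependence inequalities

In the next two lemmas, $\nu$ has density proportional to $e^U$ with respect to a product probability measure, $U$ is a local sum with $\|U\|_\infty\le C$, and (1) holds. Write $\nu^z=\nu(\cdot\mid Z_D=z)$, and let $\kappa$ denote the third joint cumulant.

Part (a) below is a standard martingale argument (Külske 2003). The device of averaging over separating shells is adapted from Chen et al. (2025). Shao and Shi (2026) use a similar device to prove stability under complex perturbations.

**Lemma 2.** *Let $F,F'$ be bounded and let $f,g,h$ be local sums.*

*(a) $|\operatorname{Cov}(F,F')|\le[\operatorname{osc}F,\operatorname{osc}F']$ and $\log\nu(e^{F-\nu F})\le C\|\operatorname{osc}F\|_2^2$. The same bounds hold under every $\nu^z$.*

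*(b) $|\operatorname{Cov}(f,g)|\le\min\{[|f|_\infty,|g|_1],\ [|f|_2,|g|_2]\}$.*

*(c) Let $U',f',g'$ be obtained by changing terms within a bounded distance of $j$, with $\|U'\|_\infty\le C$, and let $\nu'\propto e^{U'}$. Then*
$$|\nu'f'-\nu f|\le[1_j,|f|_1+|f'|_1],$$
$$|\operatorname{Cov}_{\nu'}(f',g')-\operatorname{Cov}_\nu(f,g)|\le[1_j,|f|_2+|f'|_2,|g|_2+|g'|_2].$$

*(d) $|\kappa(f,g,h)|\le[|f|_2,|g|_2,|h|_\infty]$.*

*Proof. Step 1: martingale increments.* Reveal the coordinates one at a time under $\nu^z$. By (1), the martingale increment of $F$ at unit $l$ is at most $(\Gamma\operatorname{osc}F)_l$ in absolute value. Orthogonality of increments and the Azuma–Hoeffding inequality give (a). Revealing only a set $B$ gives
$$|\operatorname{Cov}_{\nu^z}\{\nu^z(f\mid Z_B),\nu^z(g\mid Z_B)\}|\le\sum_{l\in B}w_l,\qquad w_l=(\Gamma\operatorname{osc}f)_l(\Gamma\operatorname{osc}g)_l. \tag{S2}$$

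*Step 2: changing one conditioned value.* Let $M_i$ be the supremum of $|\operatorname{Cov}_{\nu^z}(f,g)-\operatorname{Cov}_{\nu^{z'}}(f,g)|$ over $D\ni i$ and $z,z'$ differing only at $i$. It is finite. Let $d\ge1$ be a common range of $U,f,g$, and put $R=\lceil4K\rceil$ and $L=2dR$. Define balls $B_k=B(i,2dk)$ and disjoint shells $\Sigma_k=B_k\setminus B_{k-1}$ for $k=1,\dots,R$.

No term of $U,f,g$ involves both $B_{k-1}$ and $V\setminus B_k$. Hence $\operatorname{Cov}_{\nu^z}(f,g\mid Z_{B_k})$ is a function of $Z_{\Sigma_k}$ alone, and it is the same function for $z$ and $z'$. Its oscillation at $l\in\Sigma_k$ is at most $M_l$. The law of total covariance, (S2), and (1) give
$$M_i\le2(\mathbb B_Lw)_i+\sum_{l\in\Sigma_k}\Gamma_{il}M_l.$$
Averaging over $k$ gives $M\le2\mathbb B_Lw+\Gamma M/R$. The row and column sums of $\Gamma/R$ are at most $1/4$, so iteration yields $M\le\Lambda w$. That is, $M_i\le[1_i,|f|_\infty,|g|_\infty]$.

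*Step 3: part (c) with suprema.* Take a ball $B$ of bounded radius about $j$ that contains all variables of the changed terms. Given $Z_B$, the laws $\nu$ and $\nu'$ agree, and $f'-f$ and $g'-g$ are constant. The two conditional covariances therefore agree, and as functions of $Z_B$ they vary by at most $\sum_{l\in B}M_l$.

By (1), all values of $\nu(f\mid Z_B)$ and $\nu'(f'\mid Z_B)$ lie in an interval of length $[1_j,|f|_\infty+|f'|_\infty]$, and similarly for $g$. The laws of total expectation and total covariance give (c) with every local norm replaced by $|\cdot|_\infty$.

*Step 4: passing to integral norms.* Let $\bar f_i=\nu(f_i\mid Z_{V\setminus B(i,d)})$. This function involves only $B(i,3d)$, has the same mean as $f_i$, and satisfies $|\bar f|_\infty\le C|f|_1$. If $l\notin B(i,4d)$, conditioning twice gives $\nu(f_ig_l)=\nu(\bar f_ig_l)=\nu(\bar f_i\bar g_l)$. Therefore
$$\operatorname{Cov}(f,g)=\operatorname{Cov}(\bar f,\bar g)+\nu\phi,\qquad \phi_i=\sum_{l\in B(i,4d)}(f_ig_l-\bar f_i\bar g_l).$$
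Coordinatewise, $|\phi|_1$ is at most both $|f|_2\cdot\Lambda|g|_2$ and $|f|_\infty\cdot\Lambda|g|_1$. Together with (a), this proves (b).

Under the change in (c), only terms of $\bar f,\bar g,\phi$ near $j$ change. Step 3 applied to $\bar f$ gives the first bound in (c). That bound applied to $\phi$, together with Step 3 applied to $(\bar f,\bar g)$, gives the second.

*Step 5: third cumulants.* For $h_j\ne0$, let $s=1/(4\sup|h_j|)$ and $\nu'=\{1+s(h_j-\nu h_j)\}\nu$. Direct expansion gives
$$s\,\kappa(f,g,h_j)=\operatorname{Cov}_{\nu'}(f,g)-\operatorname{Cov}_\nu(f,g)+(\nu'f-\nu f)(\nu'g-\nu g).$$
By (c), the right side is at most $[1_j,|f|_2,|g|_2]$ in absolute value. Dividing by $s$ and summing over $j$ gives (d). ∎

**Lemma 3.** *There are $\varepsilon_0>0$ and a kernel $\Gamma'$, depending only on $\Gamma$, the graph, and the constants, such that the law proportional to $e^g\nu$ satisfies (1) with $\Gamma'$ for every local sum $g$ with $\|g\|_\infty\le\varepsilon_0$. The number $\varepsilon_0$ depends only on the constants.*

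*Proof.* Use the shells of Step 2. Let $\tau_0^{-1}$ be four times an upper bound, in terms of $\Delta$, on the size of a ball of radius $L$. For $s\in[0,1]$ let $\nu_s\propto e^{sg}\nu$. Let $\tau(s)$ be the supremum, over all conditionings and all balls of radius $L$, of the total variation distance between the marginals of $\nu_s^z$ and $\nu^z$ on the ball. Then $\tau$ is continuous and $\tau(0)=0$.

Suppose $\tau(s)\le\tau_0$. For bounded $F$, let $m_i=\sup|\nu_s^zF-\nu_s^{z'}F|$, with the supremum taken as in Step 2. Freezing the arguments of $F$ in $B_{k-1}$ at fixed values changes it by at most $(\mathbb B_L\operatorname{osc}F)_i$.

The conditional mean of the frozen function given $Z_{B_k}$ depends only on $Z_{\Sigma_k}$ and is the same for $z$ and $z'$. It equals the conditional mean of $F$ when $Z_{B_{k-1}}$ is set to the frozen values, so its oscillation at $l$ is at most $m_l$. Comparing $\nu_s$ with $\nu$ on the shell and applying (1),
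$$m_i\le2(\mathbb B_L\operatorname{osc}F)_i+\sum_{l\in\Sigma_k}(\Gamma_{il}+2\tau_0)m_l.$$
The matrix $P=(\Gamma+2\tau_0\mathbb B_L)/R$ has row and column sums at most $1/2$. Averaging over $k$ and iterating shows that $\nu_s$ satisfies (1) with $\Gamma'=2\sum_{q\ge0}P^q\mathbb B_L$.

Consequently, while $\tau(s)\le\tau_0$, Lemma 2(a) gives
$$|\partial_s\nu_s^z(E)|=|\operatorname{Cov}_{\nu_s^z}(1_E,g)|\le C\varepsilon_0$$
for every event $E$ determined by a ball of radius $L$. Choose $\varepsilon_0$ with $C\varepsilon_0\le\tau_0/2$. Then $\tau$ cannot reach $\tau_0$ on $[0,1]$. ∎

In particular, (B1) continues to hold, with new constants, when $\Theta$ is enlarged by a small fixed radius in $\|\cdot\|_\infty$. The conditions on $\theta_A$ and $\theta_Y$ are separate, so $\Theta$ may also be replaced by the product of its two projections.

Now apply Lemma 2 to $p(\cdot\mid a)$. Changing $a_j$ is a change of the kind in part (c). Local norms at a fixed $a$ are at most $C$ times those under $\lambda_*$, because each term involves boundedly many binary treatments. Thus, as functions of $A$,
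$$\operatorname{osc}_j\mathbb E(f\mid A)\le[1_j,|f|_1],\qquad \operatorname{osc}_j\operatorname{Cov}(f,g\mid A)\le[1_j,|f|_2,|g|_2]. \tag{S3}$$
For local sums of treatments alone, the three local norms are comparable.

**Lemma 4.** *Let $Z=f+F(A)$, where $f$ is a local sum. With probability at least $1-2e^{-x}$,*
$$|Z-\mathbb EZ|\le C(\|f\|_2+\|\operatorname{osc}F\|_2)\sqrt x+C\|f\|_\infty x.$$

*Proof.* Let $|s|\|f\|_\infty\le\varepsilon_0$. The second derivative of $\log\mathbb E(e^{sf}\mid A)$ is a variance under a tilted law, so it is at most $C\|f\|_2^2$ by Lemmas 3 and 2(b). Apply Lemma 2(a) and (S3) to $\mathbb E(f\mid A)+F$. This gives
$$\log\mathbb Ee^{s(Z-\mathbb EZ)}\le Cs^2(\|f\|_2+\|\operatorname{osc}F\|_2)^2,$$
and Chernoff's bound finishes the proof. ∎

### A.4 Second-order expansions

Extend (2) to pairs $f=(f_A,f_Y)$ of local sums, where $f_A$ involves treatments only. The norm of a pair is the sum of the two norms. Put
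$$\mathcal J_\theta(f,g)=\mathbb E_\theta\{S_\theta(f)S_\theta(g)\}=\operatorname{Cov}_\theta(f_A,g_A)+\mathbb E_\theta\operatorname{Cov}_\theta(f_Y,g_Y\mid A).$$

**Lemma 5.** *Let $\theta,\vartheta\in\Theta$, $\eta=\theta-\vartheta$, and $h\in\mathbb H$.*

*(a) $\|b_\theta\|_\infty\le C$, $\ \|b_\theta-b_\vartheta\|\le C\|\eta\|$, and $|n\Psi(\theta)-n\Psi(\vartheta)-\langle b_\vartheta,\eta\rangle|\le C\|\eta\|^2$.*

*(b) $\|I_\theta h\|\le C\|h\|$, $\ \|I_\theta h\|_\infty\le C\|h\|_\infty$, and $\|(I_\theta-I_\vartheta)h\|\le C\|h\|_\infty\|\eta\|$.*

*(c) $|\mathbb E_\theta S_\vartheta(h)-\langle I_\vartheta h,\eta\rangle|+|\mathbb E_\theta W_\vartheta(h)-\langle h,\eta\rangle|\le C\|h\|_\infty\|\eta\|^2$.*

*Proof.* Centering a function of the variables in $T$ multiplies its $L_1$ norm by at most $2^{|T|}$. By duality, a linear functional bounded by $M\sum_T\int|h_T|\,d\lambda_*$ therefore has a representer with a version satisfying $\|\cdot\|_\infty\le CM$. Such versions are used throughout.

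(a) Let $G_i(a)=\mathbb E(Y_i\mid A=a)$. Regard $\psi_i=\sum_aQ_i(a)G_i(a)$ as a function of $\theta_Y$ and of the policy probabilities $q_j$, in which it is multilinear. The first two derivatives of $G_i$ in $\theta_Y$ are a conditional covariance and a conditional third cumulant. For arbitrary directions $\eta,\eta'$, Lemma 2 and (S3) bound the partial derivatives by
$$|\partial_{q_j}\psi_i|\le[1_i,1_j],\qquad |\partial_\eta\psi_i|\le[1_i,|\eta|_1],$$
$$|\partial_{q_j}\partial_\eta\psi_i|\le[1_i,1_j,|\eta|_2],\qquad |\partial_\eta\partial_{\eta'}\psi_i|\le[1_i,|\eta|_2,|\eta'|_2].$$

Let $a^1$ and $a^0$ denote $a$ with $a_j$ set to 1 and 0. The function $f=\exp\{\theta_Y(y,a^1)-\theta_Y(y,a^0)\}$ involves only $B(j,2)$ and is bounded above and below. Moreover,
$$G_i(a^1)-G_i(a^0)=\frac{\operatorname{Cov}(Y_i,f\mid A=a^0)}{\mathbb E(f\mid A=a^0)}.$$
Applying (S3) to the numerator and denominator gives $|\partial_{q_k}\partial_{q_j}\psi_i|\le[1_i,1_j,1_k]$.

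Lemma 2 for $H$, with the smoothness of the policy, gives $|\partial_\eta q_j|\le[1_j,|\eta|_1]$ and $|\partial_\eta\partial_{\eta'}q_j|\le[1_j,|\eta|_2,|\eta'|_2]$. By the chain rule and multilinearity, the total first and second derivatives of $\psi_i$ are bounded by $[1_i,|\eta|_1]$ and $[1_i,|\eta|_2,|\eta'|_2]$. Summing over $i$ and using (S1),
$$n|\partial_\eta\Psi|\le C\sum_T\int|\eta_T|\,d\lambda_*,\qquad n|\partial_\eta\partial_{\eta'}\Psi|\le C\|\eta\|\|\eta'\|.$$
Duality and integration along the segment from $\vartheta$ to $\theta$ give (a).

(b) Differentiation gives
$$\partial_\eta\mathcal J(f,g)=\kappa(f_A,g_A,\eta_A)+\mathbb E\,\kappa(f_Y,g_Y,\eta_Y\mid A)+\operatorname{Cov}\{\eta_A,\operatorname{Cov}(f_Y,g_Y\mid A)\}.$$
Each term is at most $[|f|_\infty,|g|_2,|\eta|_2]$ in absolute value. This follows from Lemma 2(d) for the first two terms, and from Lemma 2(a) and (S3) for the third. With Lemma 2(b) and (S1),
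$$\begin{aligned}|\mathcal J_\theta(f,g)|&\le C\min(\|f\|_2\|g\|_2,\ \|f\|_\infty\|g\|_1),\\ |\mathcal J_\theta(f,g)-\mathcal J_\vartheta(f,g)|&\le C\|f\|_\infty\|g\|_2\|\eta\|.\end{aligned} \tag{S4}$$
Duality gives (b).

(c) For the first term, put $\theta^s=\vartheta+s\eta$. Then
$$\mathbb E_\theta S_\vartheta(h)=\int_0^1\big\{\operatorname{Cov}_{\theta^s}(h_A,\eta_A)+\mathbb E_\theta\operatorname{Cov}_{\theta^s}(h_Y,\eta_Y\mid A)\big\}\,ds.$$
The two integrands are the treatment part of $\mathcal J(h,\eta)$ at $\theta^s$ and its outcome part at $(\theta_A,\theta^s_Y)$. Both parameters are within $\|\eta\|$ of $\vartheta$, so (S4) gives the bound.

For the second term, take $T\in\mathcal T_Y$ with anchor $i$. Put $N=N_i$ and $\varepsilon_i=(\mathbb B_2|\eta|_2)_i$. Let $\phi$ be the sum of the $\eta_{T'}$ that contain an outcome of $N$. Since $|\phi|\le C$,
$$\frac{p_\theta(y_N\mid y_{-N},a)}{p_\vartheta(y_N\mid y_{-N},a)}=1+\phi-\mathbb E_\vartheta(\phi\mid y_{-N},a)+O\Big(\phi^2+\int\phi^2\,d\lambda(y_N)\Big). \tag{S5}$$
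The remainder contributes $O(\|h\|_\infty\varepsilon_i^2)$ to $\mathbb E_\theta\{\omega_T(\vartheta)h_T\}$.

Multiply the other terms of (S5) by $h_T$ and integrate over $y_N$. Because $h_T$ is centered in $y_i$, all that survives is
$$\psi(a_N)=\sum_{T'\ni y_i}\int h_T\,\eta_{T'}\,d\lambda(y_N).$$
This depends only on $a_N$, since each such $T'$ lies in $N$, and $|\psi|\le C\|h\|_\infty\varepsilon_i$. Also $H_\theta(a_N\mid a_{-N})/H_\vartheta(a_N\mid a_{-N})=1+O(\varepsilon_i)$. Distinct centered components are orthogonal, so
$$\mathbb E_\theta\{\omega_T(\vartheta)h_T\}=2^{-|N|}\sum_{a_N}\psi(a_N)+O(\|h\|_\infty\varepsilon_i^2)=\int h_T\eta_T\,d\lambda_*+O(\|h\|_\infty\varepsilon_i^2).$$
For $T\in\mathcal T_A$, the same conclusion follows from (S5) written for $H$. Summing over $T$ and using $\sum_i\varepsilon_i^2\le C\|\eta\|^2$ proves (c). ∎

The last calculation has three further consequences. First, at $\vartheta=\theta$ the treatment part of $W_\theta(h)$ has mean zero, and the outcome part has mean zero given $A$. Thus $W_\theta(h)=S_\theta(\omega h)$, where $\omega h$ is the corresponding pair of local sums.

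Second, (S5) shows that $\omega_T(\theta)-\omega_T(\vartheta)$ has $L_2(\lambda_*)$ norm at most $C\varepsilon_i$.

Third, $\mathbb E_{\theta+sh'}W_\theta(h)=s\langle h,h'\rangle+O(s^2)$. Differentiating at $s=0$, and using (S4) for the second moment,
$$\mathbb E_\theta\{W_\theta(h)S_\theta(h')\}=\langle h,h'\rangle,\qquad \mathbb E_\theta W_\theta(h)^2\le C\|h\|^2. \tag{S6}$$

### A.5 Proof of Theorem 1

By Lemma 3, a small $\|\cdot\|_\infty$ ball about $\theta$ satisfies (B1), so Lemma 5 applies. By (S6) and the Cauchy–Schwarz inequality, $\|h\|^4\le C\|h\|^2\langle h,I_\theta h\rangle$. With Lemma 5(b), this bounds the spectrum.

The variable $\varphi^*$ is an influence function in the closed span of the scores, so it has least variance. Since $\|b_\theta\|^2\le Cn$,
$$c\|b_\theta\|^2/n\le\sigma^2\le C\|b_\theta\|^2/n\le C.$$

From here on, $C_t$ denotes a quantity of the form $Ce^{Ct}$. The spectral bound and the power series of $e^{-tI_\theta}$ give
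$$\|r_t\|\le e^{-ct}\|b_\theta\|,\qquad \|h_t\|\le C\|b_\theta\|,\qquad \|r_t\|_\infty+\|h_t\|_\infty\le C_t. \tag{S7}$$

Fix $t$ and $M'$, and consider the submodel $\theta^s=\theta+sh_t/\sqrt n$ with $|s|\le M'$. It lies in the neighborhood in (3) when $M\ge C_tM'$. By Lemma 5, uniformly in $s$,
$$\sqrt n\,\partial_s\Psi(\theta^s)=n^{-1}\langle b_\theta,h_t\rangle+o(1),\qquad \mathcal I(s)=n^{-1}\langle h_t,I_\theta h_t\rangle+o(1),$$
where $\mathcal I(s)$ is the Fisher information. Since $h_t=I_\theta^{-1}(b_\theta-r_t)$, both leading terms equal $\sigma^2\{1+O(e^{-ct})\}$.

Take a squared cosine prior on $[-M',M']$. The van Trees inequality (Gill and Levit 1995) bounds the Bayes mean squared error below by
$$\frac{\{\text{prior mean of }\partial_s\Psi(\theta^s)\}^2}{\text{prior mean of }\mathcal I(s)+O(M'^{-2})}.$$
Letting $n\to\infty$, then $M'\to\infty$, then $t\to\infty$ proves (3). ∎

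### A.6 Proof of Theorem 2

Let $Z(\vartheta)$ be the log pseudolikelihood at $\theta$ minus that at $\vartheta$, and put $\eta=\theta-\vartheta$. This is a local sum with $\|Z\|_\infty\le C$ and $\|Z\|_2\le C\|\eta\|$.

Its mean is a sum of expected Kullback–Leibler divergences between full conditionals. The divergence for $Y_i$ equals $\int_0^1(1-s)\operatorname{Var}_s(\sum_{T\ni y_i}\eta_T)\,ds$, where the variance is over $y_i$ under a density bounded above and below. By centering and orthogonality, its expectation is comparable to $\sum_{T\ni y_i}\int\eta_T^2\,d\lambda_*$. The treatment terms are handled in the same way. Hence $c\|\eta\|^2\le\mathbb EZ(\vartheta)\le C\|\eta\|^2$.

Apply Lemma 4 with $x+\ell(\vartheta)$ and take a union bound. With probability at least $1-2e^{-x}$, for all $\vartheta\in\mathcal D$,
$$c\|\eta\|^2-C\{\ell(\vartheta)+x\}\le Z(\vartheta)\le C\{\|\eta\|^2+\ell(\vartheta)+x\}. \tag{S8}$$

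Color the graph properly with $\Delta+1$ colors, and split $Z$ into $k=2(\Delta+1)$ parts by color and by variable type. Variables of one part are independent given the variables conditioned on in (4). Each part $Z_g$ is therefore a conditional log likelihood ratio, and $\mathbb Ee^{-Z_g}=1$. Jensen's inequality gives $\mathbb Ee^{-Z/k}\le1$. So, with probability at least $1-e^{-x}$,
$$Z(\vartheta)\ge-k\{\ell(\vartheta)+x\}\quad\text{for all }\vartheta\in\mathcal D. \tag{S9}$$

Compare $\widehat\theta$ with the element attaining $\rho^2$. By (S8), $Z(\widehat\theta)+2k\ell(\widehat\theta)\le C(n\rho^2+x)$. Then (S9) bounds $\ell(\widehat\theta)$, and the left inequality of (S8) bounds $\|\widehat\theta-\theta\|^2$. ∎

### A.7 Proof of Theorem 3

Fix $\vartheta\in\Theta$ and put $\eta=\theta-\vartheta$. Duhamel's formula gives
$$r_t(\theta)-r_t(\vartheta)=e^{-tI_\theta}(b_\theta-b_\vartheta)-\int_0^te^{-(t-s)I_\theta}(I_\theta-I_\vartheta)r_s(\vartheta)\,ds.$$
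By Lemma 5 and (S7), its norm is at most $C_t\|\eta\|$. Integrating in $t$ gives the same bound for $h_t$.

Let $f(\vartheta)=h_t(\vartheta)+\omega(\vartheta)r_t(\vartheta)$, so that $n\varphi_t(\vartheta)=S_\vartheta\{f(\vartheta)\}$. Then
$$\|f(\vartheta)\|_\infty\le C_t,\qquad \|f(\vartheta)\|_2\le C\sqrt n,\qquad \|f(\vartheta)-f(\theta)\|_2\le C_t\|\eta\|. \tag{S10}$$

Consider $Z=n\{\Psi(\vartheta)+\varphi_t(\vartheta)-\Psi(\theta)-\varphi_t(\theta)\}$. By Lemma 5(a) and (c),
$$\mathbb E_\theta Z=\langle I_\vartheta h_t(\vartheta)+r_t(\vartheta)-b_\vartheta,\ \eta\rangle+O(C_t\|\eta\|^2).$$
The inner product is zero by construction.

Put $g=f(\vartheta)-f(\theta)$. Up to an additive constant, $Z=g_A+g_Y+F(A)$, where
$$F(A)=-\mathbb E_\theta(g_Y\mid A)+\int_0^1\operatorname{Cov}_{\vartheta+s\eta}\{f_Y(\vartheta),\eta_Y\mid A\}\,ds.$$
By (S3), (S1), and (S10), $\|\operatorname{osc}F\|_2\le C_t\|\eta\|$. Lemma 4 now gives
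$$|Z|\le C_t\{\|\eta\|^2+\ell(\vartheta)+x\}$$
with probability at least $1-2e^{-x-\ell(\vartheta)}$. A union bound over $\mathcal D$ proves the first claim.

Finally, $n\{\varphi_t(\theta)-\varphi^*\}=W_\theta(r_t)-S_\theta(I_\theta^{-1}r_t)$. This has mean zero. By (S6), it is orthogonal to all scores, and hence to $\varphi^*$. Its second moment is at most $C\|r_t\|^2\le Ce^{-ct}n\sigma^2$. ∎

### A.8 Proof of Theorem 4

(i) Integrate the tail bounds of Theorems 2 and 3. Since $\rho^2\ge1/n$, the remainder $\widehat\Psi-\Psi-\varphi_t(\theta)$ has $L_2(\mathbb P)$ norm at most $C_t\rho^2$. The triangle inequality gives (i).

(ii) The rate condition makes the remainder $o_{\mathbb P}(n^{-1/2})$. It also implies $C_t/\sqrt n\to0$ and $C_t\rho\to0$.

Let $f=f(\theta)$ and $v(A)=\operatorname{Var}(f_Y\mid A)/n$, and fix $s\in\mathbb R$. By Lemmas 3 and 2(d), a third-order Taylor expansion gives, uniformly in $A$,
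$$\log\mathbb E\big[e^{s\{f_Y-\mathbb E(f_Y\mid A)\}/\sqrt n}\mid A\big]=\tfrac12s^2v(A)+O(C_t/\sqrt n).$$
The corresponding unconditional expansion holds for $f_A$.

By Lemma 2(b) and (S10), both $v(A)$ and $\operatorname{Var}(f_A)/n$ are at most $C$. By (S3), $\operatorname{osc}_jv\le C_t/n$, so Lemma 2(a) gives $\operatorname{Var}v(A)\to0$. The Cauchy–Schwarz inequality therefore allows $v(A)$ to be replaced by its mean, and
$$\mathbb E\exp\{s\sqrt n\,\varphi_t(\theta)\}=\exp\{s^2\sigma_t^2(\theta)/2\}+o(1).$$
Since $\sigma\le\sigma_t(\theta)\le C$, passing to subsequences shows that $\sqrt n\varphi_t(\theta)/\sigma_t(\theta)\to N(0,1)$.

Because $n\sigma_t^2(\vartheta)=\mathcal J_\vartheta\{f(\vartheta),f(\vartheta)\}$, (S4) and (S10) give
$$|\sigma_t^2(\vartheta)-\sigma_t^2(\theta)|\le C_t\|\vartheta-\theta\|/\sqrt n. \tag{S11}$$
At $\vartheta=\widehat\theta$ this is $O_{\mathbb P}(C_t\rho)=o_{\mathbb P}(1)$. Slutsky's theorem gives (ii).

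(iii) The first two claims follow from Theorem 3 and (S11). For the third, enlarge $\Theta$ as described after Lemma 3. This does not change the estimator.

If $\|\theta'-\theta\|_\infty\le M/\sqrt n$, then $\|\theta'-\theta\|\le CM$. The value of $\rho^2$ at $\theta'$ is then at most $2\rho^2+CM^2/n$, and $\sigma_t(\theta')=\sigma+o(1)$ by (S11). The argument for (i), applied at $\theta'$, shows that the supremum in (3) is at most $1+o(1)$. Theorem 1 gives equality. ∎

## B Details on examples

### B.1 Verification of (B1) under (6)

Changing $y_j$ changes the full conditional of $Y_i$ by at most $\Xi_{ij}=\sum_{T\ni y_i,y_j}\sup|\theta_T|$ in total variation (Georgii 2011, proof of Proposition 8.8). Set $\Xi_{ii}=0$. The matrix $\Xi$ is symmetric, does not depend on $a$, and has row sums at most $\xi$.

Dobrushin's comparison theorem (Georgii 2011, Theorem 8.20), applied to the two conditional laws in (1), gives (1) with $\Gamma=\sum_{k\ge0}\Xi^k$. The same argument applies to $H$. The constraints (6) are convex.

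### B.2 Proof of Theorem 5

The proof uses the following facts about Ising models with nonnegative couplings.

1. With zero field, all moments of the spins are nonnegative and nondecreasing in the couplings (Griffiths' inequalities). With any field, raising a conditioned spin raises the conditional law stochastically (FKG). See Friedli and Velenik (2017, Chapter 3).
2. The mean of $\sum_iZ_i$ is concave in a constant nonnegative field (Griffiths, Hurst and Sherman 1970).
3. Let $\mathbb E^g$ denote expectation with field $g$. If $g\in[-\infty,\infty]^V$ and $h\in[0,\infty]^V$ are never both infinite at one vertex, then $\mathbb E^{g+h}Z_j-\mathbb E^{g-h}Z_j\le\mathbb E^hZ_j-\mathbb E^{-h}Z_j$ (Ding, Song and Sun 2023, Theorem 1.1).

(i) The set $\Theta_\beta$ is convex and bounded, and independent treatments have multiplier 1. For the outcomes, couple the two conditional laws in (1) monotonically. They then disagree at $j$ with probability equal to half the difference of the two means of $Z_j$.

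Apply fact 3 with $h=\infty$ at $i$ and zero elsewhere, absorbing the other conditioned values into $g$. With fact 1, this bounds the probability of disagreement by $\Gamma_{ij}=\mathbb E_0(Z_iZ_j)$. Hence $K=\max_i\chi_i$ suffices.

Conversely, take $J\equiv\beta$, $v\equiv0$, $D=\{i\}$, and $F=\sum_jZ_j$ in (1). This gives $K\ge\chi_i$.

(ii) Put $M=\sum_iZ_i$, $M_a=\sum_ia_iZ_i$, and $s=(n\bar\chi)^{-1/2}$. Since $\mathbb E_0M=0$ and $\mathbb E_0M^2=n\bar\chi$, fact 2 gives $\log\mathbb E_0e^{sM}\le s^2n\bar\chi/2=1/2$. Expanding the exponentials and using fact 1,
$$\mathbb E_0e^{sM_a}\le\mathbb E_0e^{sM}\le\sqrt e,\qquad \mathbb E_0(Me^{sM_a})\ge s\,\mathbb E_0(MM_a)=s\sum_ia_i\chi_i.$$

Under the first law, $\mu(Q)=1/2$. Under the second,
$$\mu(Q)-\frac12=\frac1{2n}\sum_aQ(a)\frac{\mathbb E_0(Me^{sM_a})}{\mathbb E_0e^{sM_a}}\ge\frac q{2\sqrt e}\sqrt{\frac{\bar\chi}n}>\frac{2q}7\sqrt{\frac{\bar\chi}n}.$$

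The Kullback–Leibler divergence of the first law from the second is $2^{-n}\sum_a\log\mathbb E_0e^{sM_a}\le1/2$. By Pinsker's inequality, their total variation distance is at most $1/2$. The events that $\widetilde\mu$ lies strictly within $(q/7)\sqrt{\bar\chi/n}$ of the two targets are disjoint. The two error probabilities therefore sum to at least $1/2$. ∎

### B.3 Proof of Corollary 1

If $\max_i\chi_i$ is bounded, then Theorem 5(i), Theorem 4(i) with $t=0$, and (5) give a uniformly root-$n$ estimator. If $\bar\chi$ is unbounded, Theorem 5(ii) rules one out. On a vertex-transitive graph all $\chi_i$ are equal, which proves (i).

For (ii), $\mathbb E_0(Z_iZ_j)$ is at most the sum of $(\tanh\beta)^{\text{length}}$ over self-avoiding paths from $i$ to $j$ (Fisher 1967). Hence
$$\chi_i\le1+\sum_{k\ge1}\Delta(\Delta-1)^{k-1}(\tanh\beta)^k,$$
which is finite when $(\Delta-1)\tanh\beta<1$.

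Conversely, deleting all edges off a shortest path and using fact 1 gives $\mathbb E_0(Z_iZ_j)\ge(\tanh\beta)^{\operatorname{dist}(i,j)}$. There are $\Delta$-regular graphs of arbitrarily large girth (Erdős and Sachs 1963). Along such a sequence, $\bar\chi$ is eventually at least any given partial sum of the series above. That series diverges when $(\Delta-1)\tanh\beta\ge1$. ∎
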